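\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tl}{\mathbf{t}}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{theoL}{Theorem}
\renewcommand{\thetheoL}{\Alph{theoL}}
\newtheorem*{ThmG}{Gromov--Ruh Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[The Constant in the Almost Flat Manifold Theorem]{A Ricci-Type Flow and the Constant in Gromov's Almost Flat Manifold Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact $n$-manifold with $\diam^2|K|\le n^{-Cn}$, where $C$ is an absolute constant, is diffeomorphic to an infranil manifold. The earlier explicit constants are iterated exponentials. The proof combines a renormalized Ricci flow of coframes with an integrality property of the holonomy of short loops.
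\end{abstract}

\maketitle

\section{Introduction}

Manifolds are smooth, connected and without boundary, and $n\ge2$. The letters $C$ and $c$ denote positive \emph{absolute} constants, which may change from line to line but never depend on the dimension. The same applies to the constants implicit in $O(\cdot)$.

\begin{Def}~
\begin{enumerate}[1)]
\item A compact Riemannian manifold is \emph{$\epsilon$-flat} if its sectional curvature $K$ satisfies $\diam^2\sup|K|\le\epsilon$.
\item Let $G$ be a simply connected nilpotent Lie group and $\Phi$ a finite group of automorphisms of $G$. The quotient of $G$ by a discrete subgroup of $G\rtimes\Phi$ acting freely is an \emph{infranil manifold}. It is a \emph{nilmanifold} if $\Phi$ is trivial.
\end{enumerate}
\end{Def}

\begin{ThmG}[\cite{Gro78,Ruh82}]
For every $n$ there is $\epsilon_n>0$ such that all $\epsilon_n$-flat $n$-manifolds are diffeomorphic to infranil manifolds.
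\end{ThmG}

How small must $\epsilon_n$ be? Gromov's argument gives a tower of exponentials. The value usually quoted from the monograph of Buser and Karcher \cite{BK81} is $\exp(-\exp(\exp n^2))$, and it concerns only the existence of a finite cover which is a nilmanifold. To our knowledge this has not been improved, and no value has been given for Ruh's refinement. Later proofs and extensions, such as \cite{Ron19,HKRX,Kap21,CWY22,CL23}, either argue by compactness or use the theorem as an input. In the other direction, Guzhvina \cite{Guz08} showed that $\epsilon_n\le Cn^{-2}$.

Our first result replaces the tower by a single exponential.

\begin{theoL}\label{A}
There is an absolute constant $C_*$ with the following property. Let $(M^n,g)$ be $\epsilon$-flat, where $0<\epsilon\le n^{-C_*n}$.
\begin{enumerate}[1)]
\item $M$ is diffeomorphic to an infranil manifold.
\item The diffeomorphism can be chosen so that a metric $g_\infty$ induced by a left-invariant metric of $G$ satisfies $e^{-\delta}g\le g_\infty\le e^{\delta}g$, where $\delta=n^{Cn}\epsilon^{1/8}$.
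\end{enumerate}
\end{theoL}

In using a parabolic flow we follow Chen, Wei and Ye \cite{CWY22}. They show that if the curvature is small against a global constant of the manifold, in their case the squared Sobolev constant, then diffusion absorbs the reaction terms of the Ricci flow. The flow then runs for its natural time span with controlled diameter, however collapsed the manifold is. At the end of that span they apply the Gromov--Ruh Theorem, which is not available to us. We instead remove from the Ricci flow the part which moves left-invariant metrics. A pointwise smoothing estimate then gives a contraction, and it can be iterated for all time.

Let $\omega=(\omega^1,\dots,\omega^n)$ be a coframe, with dual frame $e_i$ and metric $g_\omega=\sum\omega^a\otimes\omega^a$. Its \emph{torsion} is the array of functions $T^a_{ij}=d\omega^a(e_i,e_j)$. Write $D_i$ for differentiation of functions along $e_i$, and sum over repeated indices. The flow is
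\begin{equation}\label{flow}
\frac{\partial\omega^a}{\partial t}=F^a_j\,\omega^j,\qquad F^a_j=D_iT^a_{ij}.
\end{equation}
The metric then evolves by $\partial_tg=-2Ric+\mathcal L_Yg+T*T$, where $Y=T^i_{ia}e_a$. This identity explains the title, but we shall not use it.

\begin{theoL}\label{B}
Let $\omega_0$ be a coframe on a compact manifold $M^n$. Let $d_0$ be the diameter of $g_{\omega_0}$, put $T_0=\sup|T(\omega_0)|$, and assume that $\delta:=n\,d_0T_0\le c$. Then \eqref{flow} has a solution on $[0,\infty)$ starting at $\omega_0$, and
\[
|T|\le4T_0,\qquad |DT|\le\frac{CT_0}{\sqrt t}\,e^{-ct/d_0^2},\qquad e^{-C\delta}g_{\omega_0}\le g_{\omega(t)}\le e^{C\delta}g_{\omega_0}.
\]
The solution converges smoothly to a coframe whose dual frame spans a nilpotent Lie algebra. If a finite group $P$ acts on $M$ with $a^*\omega_0=\rho(a)\omega_0$ for a homomorphism $\rho:P\to O(n)$, then the solution can be chosen to satisfy the same relation.
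\end{theoL}

The constant in Theorem \ref{B} is polynomial in $n$. The next theorem shows that the exponential loss in Theorem \ref{A} comes from the holonomy alone.

\begin{theoL}\label{C}
Let $(M^n,g)$ be $cn^{-2}$-flat. Suppose that at some point every loop of length at most $10\diam$ has holonomy within $cn^{-3}$ of the identity in operator norm. Then $M$ is diffeomorphic to a nilmanifold.
\end{theoL}

Theorem \ref{A} does not determine the order of the optimal constant. We now know that it lies between $n^{-Cn}$ and $Cn^{-2}$, and whether it is polynomial remains open.

For the upper bound, take the mapping torus of the companion matrix of $x^{2k}+3x^k+1$, with a base circle of length one and very small fibres. Its fundamental group has exponential growth, and its natural metric has $\diam\le1$ and $|K|\le k^{-2}$. Our method, on the other hand, cannot reach a polynomial bound, because it passes to a cover with almost trivial holonomy. A permutation matrix of size $n-1$ can have order $e^{c\sqrt{n\log n}}$. For its flat mapping torus, such a cover has superpolynomial diameter.

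Several ingredients are classical. The product of short loops and the iterated commutator argument are due to Gromov \cite{Gro78,BK81}. The plan of building a flat connection and then making its torsion parallel is Ruh's \cite{Ruh82}. The topological conclusion of Theorem \ref{B}, with a constant depending on $n$, is in \cite{Gha89,GMR90}, and heat flows of Cartan connections appear in \cite{Min88}. We also use Korkine--Zolotarev reduction, and a count of matrices by their traces in the manner of \cite{Bli04,DGS77}.

The improvement comes from two new steps. Proposition \ref{rigid} shows that small rotations are extremely small, using neither a bound on the degree of nilpotency nor a supply of almost translations. Proposition \ref{gap} shows that traces of holonomies are almost integers. This cuts the number of holonomy classes down to $n^{6n}$ before any group has been found.

\section{Preliminaries}

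We write $\|\cdot\|$ for operator norms and $|\cdot|$ for Euclidean norms of vectors, matrices and arrays. Paths are piecewise smooth. The length of a path $\sigma$ is $|\sigma|$, its reverse is $\bar\sigma$, and $\sigma\sigma'$ traverses $\sigma$ first.

Let $(M,g)$ be compact with $|K|\le\epsilon$. Fix $p\in M$ and identify $T_pM$ with $\R^n$. For a path $\sigma$ from $x$ to $y$, let $h(\sigma):T_yM\to T_xM$ be parallel transport backwards along $\sigma$. Let $\tl(\sigma)=\int h(\sigma|_{[0,s]})\sigma'(s)\,ds\in T_xM$ be the endpoint of its development. Then
\[
h(\sigma\sigma')=h(\sigma)h(\sigma'),\qquad \tl(\sigma\sigma')=\tl(\sigma)+h(\sigma)\tl(\sigma').
\]
Moreover $|\tl(\sigma)|\le|\sigma|$, with equality for geodesics. Loops are based at $p$.

On the ball of radius $\epsilon^{-1/2}$, the differential of $\exp_p$ and its inverse have norm at most $2$. By the Gauss lemma, a loop $\sigma$ of length $\ell<\epsilon^{-1/2}$ lifts to a path $\tilde\sigma$ in $T_pM$ which starts at $0$ and stays in the ball of radius $\ell$. Let $[\sigma]$ be the geodesic loop whose initial vector is the endpoint of $\tilde\sigma$. Gromov's product of geodesic loops is $\alpha*\beta=[\alpha\beta]$. It is associative, with inverse $\bar\alpha$, as long as the total length is less than $\epsilon^{-1/2}$ \cite[\S2.2]{BK81}.

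\begin{Lem}[cf.\ {\cite[\S2.3]{BK81}}]\label{loops}
If $|\sigma|\le\ell<\epsilon^{-1/2}$, then
\[
\|h([\sigma])-h(\sigma)\|\le C\epsilon\ell^2,\qquad |\tl([\sigma])-\tl(\sigma)|\le C\epsilon\ell^3.
\]
If $\sigma=\alpha\beta$ with $\alpha,\beta$ geodesic loops, these bounds improve to $C\epsilon|\alpha||\beta|$ and $C\epsilon\ell|\alpha||\beta|$.
\end{Lem}

\begin{proof}
The pair $(h,\tl)$ is the holonomy of the affine Cartan connection, whose curvature is $(Rm,0)$. By polarization, $|Rm(X,Y)Z|\le C\epsilon|X\wedge Y||Z|$. So a homotopy of area $\mathcal A$ through paths of length at most $\ell$ changes $h$ by at most $C\epsilon\mathcal A$, and $\tl$ by at most $C\epsilon\ell\mathcal A$.

Replace ever longer initial pieces of $\tilde\sigma$ by radial segments. This sweeps out the cone over $\tilde\sigma$, of area at most $C\ell^2$. If $\sigma=\alpha\beta$ and $|\beta|\le|\alpha|$, the lift of $\alpha$ is radial, and the area is at most $C|\alpha||\beta|$. If $|\beta|>|\alpha|$, apply this to $\bar\beta\bar\alpha$ and invert.
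\end{proof}

\begin{Lem}[\cite{GKR74,Kaz82}]\label{kazhdan}
Let $P$ be a finite group and let $\rho_0:P\to O(n)$ satisfy $\|\rho_0(ab)-\rho_0(a)\rho_0(b)\|\le\phi\le c$ for all $a,b$. Then there is a homomorphism $\rho:P\to O(n)$ with $\|\rho-\rho_0\|\le C\phi$.
\end{Lem}

Indeed, replace $\rho_0(a)$ by the orthogonal polar factor of the mean of $\rho_0(ab)\rho_0(b)^{-1}$ over $b$. This moves $\rho_0$ by $O(\phi)$ and reduces the defect to $O(\phi^2)$, so one can iterate. The next lemma is a form of the Zassenhaus lemma.

\begin{Lem}\label{nil}
Let $M$ be compact with a coframe of constant torsion, and let $\mathfrak g$ be the Lie algebra spanned by the dual frame. If $\diam\le1$ and $|[X,Y]|\le10^{-4}|X||Y|$ on $\mathfrak g$, then $\mathfrak g$ is nilpotent.
\end{Lem}

\begin{proof}
We use induction on the dimension, dimension zero being trivial. Write $M=\Gamma\backslash G$ with $G$ simply connected, and put $E(X)=\Gamma\exp X$ and $p=E(0)$. In the given frame, $dE_X=(1-e^{-\ad X})/\ad X$. This is within $1/100$ of the identity for $|X|\le100$. Hence paths lift through $E$, and the velocity changes by at most $1/50$ of its norm. Let $\mathcal S$ be the finite set of $X$ with $|X|\le50$ and $E(X)=p$.

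For a unit vector $v$, lift a shortest path from $E(10v)$ to $p$, starting at $10v$. It ends at a point of $\mathcal S$ within distance $2$ of $10v$. So the elements of $\mathcal S$ of norm at most $12$ span $\mathfrak g$. Let $Z$ be a shortest nonzero element of $\mathcal S$.

Let $X\in\mathcal S$ with $|X|\le12$, and put $Z'=e^{\ad X}Z$. Then $\exp Z'=\exp X\exp Z\exp(-X)\in\Gamma$ and $|Z'-Z|\le|Z|/100$. The segment from $Z$ to $Z'$ maps to a loop at $p$. Its lift starting at $0$ ends at some $W\in\mathcal S$ with $|W-(Z'-Z)|\le|Z'-Z|/10$. Thus $|W|<|Z|$, so $W=0$ and $Z'=Z$. Since $(e^{\ad X}-1)/\ad X$ is invertible, $[X,Z]=0$. Therefore $Z$ is central.

The flow of $Z$ commutes with the transitive right action of $G$ on $M$. So all its orbits have minimal period one, and it defines a free circle action. The quotient satisfies the hypotheses with the algebra $\mathfrak g/\R Z$ and the quotient norm. This algebra is nilpotent by induction, and hence so is $\mathfrak g$.
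\end{proof}

We next compute the evolution of the torsion under \eqref{flow}. Put $\Delta_\omega=D_iD_i$. This operator is elliptic without zeroth order term, so the maximum principle applies to it. We have $[D_i,D_j]=-T^l_{ij}D_l$ and $\partial_te_j=-F^a_je_a$. Also $d^2\omega=0$ gives
\[
D_iT^a_{jk}+D_jT^a_{ki}+D_kT^a_{ij}=T*T,
\]
where $*$ between arrays denotes a sum of contractions. Therefore
\begin{align*}
\partial_tT^a_{jk}&=D_jF^a_k-D_kF^a_j+F*T\\
&=D_i(D_jT^a_{ik}-D_kT^a_{ij})+T*DT=\Delta_\omega T^a_{jk}+T*DT.
\end{align*}
Every reaction term contains a derivative of $T$. Differentiating further, we get
\begin{equation}\label{evol}
(\partial_t-\Delta_\omega)D^kT=\sum_{i+j=k+1}D^iT*D^jT,\qquad k\ge0.
\end{equation}
For $k\le1$ the right side has a bounded number of terms. Contractions between two factors cost nothing in the Euclidean norm. Each term contains at most one trace within a single factor, which costs $\sqrt n$. Hence, for a suitable absolute constant $C_0$, the array $S=C_0nT$ satisfies $|F|\le|DS|$ and
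\begin{equation}\label{evolS}
|(\partial_t-\Delta_\omega)S|\le|S||DS|,\qquad |(\partial_t-\Delta_\omega)DS|\le|S||D^2S|+|DS|^2.
\end{equation}

\section{Some Estimates for the Holonomy}

Except in Lemma \ref{average}, we assume in this section that $\diam\le1$ and $|K|\le\epsilon\le n^{-C_*n}$. We shall impose finitely many smallness conditions of the form $n^{Cn}\epsilon^{1/8}\le1$, with $C$ independent of $C_*$. They all hold once $C_*$ is large.

For $v\in\R^n$, let $\sigma_v$ be the geodesic with initial vector $v$, followed by a shortest path back to $p$. Then
\begin{equation}\label{dense}
|\sigma_v|\le|v|+1,\qquad |\tl(\sigma_v)-v|\le1.
\end{equation}

\subsection{}

Put $\Lambda=\epsilon^{-1/4}$. For a geodesic loop $\alpha$ set
\[
m(\alpha)=\begin{pmatrix}h(\alpha)&\tl(\alpha)/\Lambda\\0&1\end{pmatrix},\qquad \xi(\alpha)=m(\alpha)-I.
\]
Then $|\alpha|\le\Lambda|\xi(\alpha)|$. The matrix $\xi(\alpha)$ belongs to the space $\mathcal M$ of matrices with vanishing last row. This space has dimension $n^2+n$, and we write its elements as pairs (matrix, vector). By Lemma \ref{loops},
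\begin{equation}\label{prod}
|m(\alpha*\beta)-m(\alpha)m(\beta)|\le\Lambda^{-3}|\alpha||\beta|\qquad\text{if }|\alpha|,|\beta|\le10\Lambda.
\end{equation}

Write $\beta^\alpha=\alpha*\beta*\bar\alpha$, where $|\alpha|\le3\Lambda$ and $|\beta|\le\Lambda$. Applying \eqref{prod} to both sides of $\beta^\alpha*\alpha=\alpha*\beta$ gives
\[
|m(\beta^\alpha)m(\alpha)-m(\alpha)m(\beta)|\le\Lambda^{-2}|\alpha|\,(|\xi(\beta)|+|\xi(\beta^\alpha)|).
\]
Since $\|m(\alpha)^{\pm1}\|\le4$, it follows that $|\xi(\beta^\alpha)|\le C|\xi(\beta)|$, and then that
\begin{equation}\label{conj}
|\xi(\beta^\alpha)-m(\alpha)\xi(\beta)m(\alpha)^{-1}|\le C\Lambda^{-2}|\alpha||\xi(\beta)|.
\end{equation}

\begin{Lem}\label{cone}
Let $0<\mu\le1/10$ and $\kappa=c\mu^2n^{-2}$. Let $\gamma$ be a geodesic loop with $\theta=\|h(\gamma)-I\|\in(0,\kappa]$ and $|\gamma|\le\kappa\theta\Lambda$. Put $U=\operatorname{diag}(h(\gamma),1)$, and $B\xi=U\xi U^{-1}-\xi$ for $\xi\in\mathcal M$. Then every geodesic loop $\beta$ with $|\xi(\beta)|\le\kappa$ satisfies
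\[
|B\xi(\beta)|\le3\mu\theta\,|\xi(\beta)|.
\]
\end{Lem}

\begin{proof}
Let $\beta'=\beta^\gamma*\bar\beta$, and write $\xi=\xi(\beta)$, $\xi'=\xi(\beta')$. We have $\|B\|\le2\theta$ and $\|m(\gamma)^{\pm1}-U^{\pm1}\|\le\kappa\theta$. So \eqref{conj} gives
\[
\xi(\beta^\gamma)-\xi=B\xi+O(\kappa\theta|\xi|).
\]
Applying \eqref{prod} to $\beta'*\beta=\beta^\gamma$ gives $|\xi'-(\xi(\beta^\gamma)-\xi)|\le2|\xi'||\xi|\le2\kappa|\xi'|$. Hence
\begin{equation}\label{lin}
|\xi'|\le C\theta|\xi|\le\tfrac12|\xi|,\qquad |\xi'-B\xi|\le C\kappa\theta|\xi|.
\end{equation}

The operator $B$ is normal, being an orthogonal map minus the identity. It has at most $n^2+n$ singular values. So some interval $(s_-,s_+)\subset[\mu\theta/2,\mu\theta]$ of length $\mu\theta/(4n^2)$ contains none of them. Decompose $\xi=\xi_++\xi_-$ according to the singular values $\ge s_+$ and $\le s_-$. This splitting is orthogonal and $B$-invariant. Let
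\[
\mathcal C=\{\xi\ne0:\ |\xi_+|\ge\mu|\xi_-|\}.
\]
If $\xi\in\mathcal C$, then $|\xi|\le2|\xi_+|/\mu$, and \eqref{lin} gives
\[
|\xi'_+|-\mu|\xi'_-|\ge\big(s_+-s_--C\kappa\theta/\mu\big)|\xi_+|>0
\]
by the choice of $\kappa$. Thus $\xi'\in\mathcal C$.

Suppose that $|B\xi|>3\mu\theta|\xi|$. Since $|B\xi|\le2\theta|\xi_+|+\mu\theta|\xi|$, we have $\xi\in\mathcal C$. Iterating $\beta\mapsto\beta'$ then produces nonconstant geodesic loops whose lengths tend to zero. This is impossible, because the injectivity radius at $p$ is positive.
\end{proof}

We shall apply this to the conjugates of $\gamma$. It will say that they almost commute, although their axes pass through every point. The following lemma excludes this.

\begin{Lem}\label{commute}
Let $Q(y)$ be a measurable family of nonnegative symmetric $n\times n$ matrices of operator norm one, indexed by the unit ball of $\R^n$. Suppose that for all $y,y'$
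\[
\|[Q(y),Q(y')]\|\le\delta,\qquad |Q(y)Q(y')(y-y')|\le\delta.
\]
Then $\delta\ge cn^{-37}$.
\end{Lem}

\begin{proof}
We may assume $\delta\le1$. Let $y,y'$ be independent and uniformly distributed in the ball. A prime indicates evaluation at $y'$. As is customary in approximate joint diagonalization, choose a unit vector $v$ maximizing $\lambda=\E\langle Qv,v\rangle^2$. Since $\tr\E Q\ge1$, we have $\lambda\ge n^{-2}$. Put
\[
q=\langle Qv,v\rangle\in[0,1],\qquad w=Qv-qv\perp v,\qquad H=\E[qQ].
\]
The first and second variations at $v$ give
\[
Hv=\lambda v,\qquad 2\,\E\langle w,u\rangle^2\le\langle(\lambda-H)u,u\rangle\quad\text{for }u\perp v.
\]
Take $u=w'$. Then $(\lambda-H)w'=[Q',H]v$ has norm at most $\delta$. Averaging over $y'$ gives $|\E\,ww^T|^2=\E\langle w,w'\rangle^2\le\delta$. Taking the trace, we obtain $\E|w|\le(n\delta)^{1/4}$.

Now $Q'Qv=qq'v+qw'+Q'w$ and $|\langle y-y',Q'Qv\rangle|\le\delta$. Therefore
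\[
\E\big[qq'|\langle y-y',v\rangle|\big]\le\delta+4\,\E|w|\le5(n\delta)^{1/4}.
\]
On the other hand, $\E[qq']\ge\lambda^2\ge n^{-4}$. The density of $\langle y,v\rangle$ is at most $n$, so the event $|\langle y-y',v\rangle|\le n^{-5}/4$ has probability at most $n^{-4}/2$. Hence the left side is at least $n^{-9}/8$.
\end{proof}

\begin{Prop}\label{rigid}
There is a number $\eta=n^{-C}$ such that every geodesic loop $\gamma$ with $\|h(\gamma)-I\|\le\eta$ satisfies
\[
\|h(\gamma)-I\|\le\frac{|\gamma|}{\eta\Lambda}.
\]
\end{Prop}

\begin{proof}
Let $\mu=cn^{-38}$, take $\kappa$ from Lemma \ref{cone}, and let $\eta\le c\kappa/\sqrt n$. Suppose that $\theta=\|h(\gamma)-I\|\le\eta$ but $|\gamma|<\eta\theta\Lambda$. Put $A=(h(\gamma)-I)/\theta$, so that $\|A\|=1$. For a geodesic loop $\alpha$ with $|\alpha|\le3\Lambda$, set
\[
A_\alpha=h(\alpha)Ah(\alpha)^{-1},\qquad y_\alpha=\tl(\alpha)/\Lambda.
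\]
By \eqref{conj},
\[
\xi(\gamma^\alpha)=\theta\,(A_\alpha,-A_\alpha y_\alpha)+O(\mu\theta).
\]
In particular $|\xi(\gamma^\alpha)|\le C\sqrt n\,\theta\le\kappa$, so Lemma \ref{cone} applies with $\beta=\gamma^\alpha$. Since $B(X,w)=\theta\,([A,X]h(\gamma)^{-1},Aw)$, it gives
\[
\|[A,A_\alpha]\|+|AA_\alpha y_\alpha|\le C\sqrt n\,\mu.
\]
For $|\alpha|,|\alpha'|\le\Lambda+1$, apply this to $\bar\alpha*\alpha'$, use \eqref{prod}, and conjugate by $h(\alpha)$. The result is
\begin{equation}\label{pair}
\|[A_\alpha,A_{\alpha'}]\|+|A_\alpha A_{\alpha'}(y_\alpha-y_{\alpha'})|\le C\sqrt n\,\mu.
\end{equation}

By \eqref{dense} and Lemma \ref{loops}, for every $|y|\le1$ there is such an $\alpha$ with $|y_\alpha-y|\le2/\Lambda$. There are only finitely many of these loops, so $\alpha$ can be chosen measurably in $y$. Put $Q(y)=A_\alpha^TA_\alpha$. Since $h(\gamma)$ is orthogonal, $A+A^T=-\theta A^TA$, and so $\|Q(y)+A_\alpha^2\|\le\theta$. By \eqref{pair}, the family $Q$ satisfies the hypotheses of Lemma \ref{commute} with $\delta=C\sqrt n\,\mu$. This contradicts the choice of $\mu$.
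\end{proof}

\subsection{}

Fix
\[
N=n^{6n},\qquad R=20N(17/\eta)^n,\qquad L=n^{C_1n}R,\qquad \tau=\frac{C_2L}{\eta\Lambda},
\]
with large absolute constants $C_1,C_2$. The numbers $N,R,L$ are at most $n^{Cn}$ and do not depend on $\epsilon$, while $\tau\le n^{Cn}\epsilon^{1/4}$.

Call a geodesic loop $\beta$ an \emph{almost translation} if $|\beta|\le L$ and $\|h(\beta)-I\|\le\eta$. Let $X\subset\R^n$ be the finite set of their vectors $\tl(\beta)$. It has the following two properties.
\begin{enumerate}[(i)]
\item If $x,y\in X$ and $|x|+|y|\le L$, then $x+y$ and $x-y$ lie within $\tau|y|$ of $X$.
\item If $x\in X$, $|x|\le L/2$, and $\sigma$ is a loop with $|\sigma|\le L$, then $h(\sigma)x$ lies within $\tau|x|$ of $X$.
\end{enumerate}
Indeed, let $x=\tl(\alpha)$ and $y=\tl(\beta)$. By Proposition \ref{rigid}, the rotations of $\alpha$ and $\beta$ have size at most $|x|/(\eta\Lambda)$ and $|y|/(\eta\Lambda)$. Now (i) follows from Lemma \ref{loops}, applied to $\alpha*\beta$ and $\alpha*\bar\beta$. Property (ii) follows from \eqref{conj} and Lemma \ref{loops}, applied to $\alpha^{[\sigma]}$. The new loops have rotations of size at most $\tau\le\eta$, so they are almost translations.

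We now choose vectors $b_1,b_2,\ldots\in X$. Let $V_j$ be the span of $b_1,\dots,b_j$. Let $\lambda_ju_j$, with $|u_j|=1$ and $\lambda_j>0$, be the component of $b_j$ orthogonal to $V_{j-1}$. Put
\[
\Pi_j=\{x:\ |\langle x,u_i\rangle|\le\tfrac35\lambda_i\ \text{ for all }i\le j\},\qquad \Pi_0=\R^n,\qquad V_0=\{0\}.
\]
If $X\cap\Pi_j=\{0\}$, set $\lambda_{j+1}=\infty$ and stop. Otherwise let $b_{j+1}$ be a nonzero element of $X\cap\Pi_j$ closest to $V_j$, and let $\lambda_{j+1}$ be its distance from $V_j$. Since $b_{j+1}$ was a competitor in the choice of $b_j$, we have $\lambda_j^2\le\lambda_{j+1}^2+\frac9{25}\lambda_j^2$, that is,
\begin{equation}\label{KZ}
\lambda_{j+1}\ge\tfrac45\lambda_j.
\end{equation}
So the $b_j$ are linearly independent, and the process stops after at most $n$ steps.

Let $k\ge0$ be the least index with $\lambda_{k+1}>10\sqrt n\max(R,\lambda_1,\dots,\lambda_k)$, and call this maximum $R_1$. Then $R_1\le(10\sqrt n)^nR$. Put $V=V_k$, and let $b^1,\dots,b^k\in V$ be the basis dual to $b_1,\dots,b_k$. For $j\le k$ we have
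\begin{equation}\label{basis}
|b_j|\le\sqrt n\,R_1,\qquad |b_j|\le C^n\lambda_j,\qquad |b^j|\le C^n/\lambda_j.
\end{equation}
The first two bounds follow from $b_j\in\Pi_{j-1}$ and \eqref{KZ}. For the third, let $e=\sum c_lb_l$. Pairing with $u_j$ gives
\[
\lambda_j|c_j|\le|e|+\tfrac35\sum_{l>j}(\tfrac54)^{l-j}\lambda_l|c_l|,
\]
and downward induction gives $\lambda_j|c_j|\le5^{k-j}|e|$.

\begin{Lem}\label{lattice}
Every $x\in X$ with $|x|\le3\sqrt n\,R_1$ lies within $C^n\tau|x|$ of the lattice $\mathbb Zb_1+\dots+\mathbb Zb_k$.
\end{Lem}

\begin{proof}
Start with $z=x$. If $z\notin\Pi_k$, choose $j\le k$ with $|\langle z,u_j\rangle|>\frac35\lambda_j$. Using (i), replace $z$ by an element of $X$ within $\tau|b_j|$ of $z\mp b_j$, where the sign is chosen to decrease $|\langle z,u_j\rangle|$. By \eqref{KZ} and \eqref{basis}, the quantity $\sum_{i\le k}10^i|\langle z,u_i\rangle|$ decreases by at least
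\[
\tfrac15\,10^j\lambda_j-\tfrac35\sum_{i<j}10^i\lambda_i-n10^n\tau|b_j|\ \ge\ \Big(\tfrac15-\tfrac3{35}-C^n\tau\Big)10^j\lambda_j\ \ge\ \lambda_j.
\]
Hence the lengths of all the $b_j$ used so far sum to at most $C^n|x|$. Thus $|z|\le C^n|x|$ throughout, and (i) remains applicable when $C_1$ is large.

The procedure therefore ends at some $z\in X\cap\Pi_k$ with $|x-z-\sum m_jb_j|\le C^n\tau|x|$ for integers $m_j$. The distance from $z$ to $V$ is at most $2|x|<\lambda_{k+1}$. So $z=0$, by the definition of $\lambda_{k+1}$.
\end{proof}

\begin{Prop}\label{gap}
There is a number $\phi\le n^{Cn}\epsilon^{1/8}$ with the following properties.
\begin{enumerate}[1)]
\item Every loop $\sigma$ with $|\sigma|\le L$ satisfies $|h(\sigma)-I|\le\phi$ or $|h(\sigma)-I|\ge1$.
\item Among the holonomies of loops of length at most $L/2$, there are at most $N$ such that every other one is within $\phi$ of one of them.
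\end{enumerate}
\end{Prop}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $V$, and let $h=h(\sigma)$ with $|\sigma|\le L$. By (ii) and Lemma \ref{lattice},
\[
hb_j=\sum_{i\le k}m_{ij}b_i+e_j,\qquad m_{ij}\in\mathbb Z,\qquad |e_j|\le C^n\tau|b_j|.
\]
By \eqref{basis}, $|b_j||b^j|\le C^n$. Since $\pi=\sum b_j\otimes b^j$, we deduce that
\begin{equation}\label{trace}
\|(I-\pi)h\pi\|\le C^n\tau,\qquad \operatorname{dist}(\tr(\pi h\pi),\mathbb Z)\le C^n\tau.
\end{equation}
Using $\bar\sigma$ in place of $\sigma$, we also get $\|\pi h(I-\pi)\|\le C^n\tau$.

Let $\mathcal H$ be the set of holonomies of loops of length at most $L/2$, and write $\hat h=\pi h\pi$. For $h,h'\in\mathcal H$, \eqref{trace} shows that
\[
\langle\hat h,\hat h'\rangle=\tr(\pi h^{-1}h'\pi)+O(C^n\tau)
\]
is within $C^n\tau$ of an integer in $[-k,k]$. This integer is $k$ when $h=h'$. Whenever it is $k$, we have $|\hat h-\hat h'|\le\phi$, where $\phi=C^n\tau^{1/2}$ with $C$ large.

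Suppose that $h_0,\dots,h_N\in\mathcal H$ and that the integer differs from $k$ for each pair of distinct indices. Put $f(s)=\prod_{m=-k}^{k-1}(s-m)$. The matrix with entries $f(\langle\hat h_i,\hat h_j\rangle)/f(k)$ differs from the identity entrywise by at most $n^{Cn}\tau$, so it is invertible. Thus the $N+1$ polynomials $f(\langle\hat h_i,\cdot\rangle)$ on $\operatorname{End}(V)$ are linearly independent. But the polynomials of degree at most $2k$ in $k^2$ variables form a space of dimension at most $(k^2+1)^{2k}\le N$. This is a contradiction. So there are at most $N$ elements $h_i\in\mathcal H$ such that each $\hat h$ is within $\phi$ of some $\hat h_i$.

We claim that $V=\R^n$. Suppose instead that $d=\dim V^\perp\ge1$. The operator norm unit ball of $\operatorname{End}(V^\perp)$ is covered by $(17/\eta)^{d^2}$ sets of diameter $\eta/4$. Together with the preceding paragraph and the off-diagonal bounds, this covers $\mathcal H$ by $N(17/\eta)^{d^2}$ sets of diameter $\eta/2$ in operator norm.

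The ball of radius $R$ in $V^\perp$ contains at least $(R/10)^d>N(17/\eta)^{d^2}$ points at mutual distance at least $10$. So for two of these points $v,w$, the loops of \eqref{dense} satisfy $\|h(\sigma_v)-h(\sigma_w)\|\le\eta/2$. By Lemma \ref{loops}, $\beta=[\bar\sigma_v\sigma_w]$ is an almost translation of length at most $3R$, and
\[
|\tl(\beta)-h(\sigma_v)^{-1}(w-v)|\le3.
\]
By \eqref{trace}, the vector $h(\sigma_v)^{-1}(w-v)$ has distance at least $9$ from $V$. So $\tl(\beta)$ has distance at least $6$ from $V$. Lemma \ref{lattice} bounds this distance by $3C^n\tau R\le1$, and the claim follows.

Thus $\hat h=h$, which gives 2). Statement 1) follows from \eqref{trace} and the identity $|h-I|^2=2(n-\tr h)$.
\end{proof}

\subsection{}

Small holonomy yields an almost parallel coframe. The following lemma is independent of the standing assumptions of this section.

\begin{Lem}\label{average}
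Let $M$ be compact with $|K|\le\epsilon$, and suppose that every point is within distance $r$ of $p$, where $\epsilon r^2\le c$. Assume that $\|h(\sigma)-I\|\le\phi$ for all loops of length at most $10r$. Then there is an $\R^n$-valued $1$-form $\omega$ such that
\[
\|\omega_x-h(\sigma)\|\le\phi,\qquad r\|\nabla\omega\|\le C(\epsilon r^2+n\phi),
\]
for every $x$ and every path $\sigma$ from $p$ to $x$ of length at most $4r$.
\end{Lem}

\begin{proof}
Let $\nu_x(s)$ count the vectors $v$ with $|v|\le s$ and $\exp_pv=x$. Lifting a shortest path from $x$ to $x'$ shows that $\nu_x(s)\le\nu_{x'}(s+2r)$ for $s\le4r$. The integral of $\nu_x(s)$ over $M$ is the volume of the ball $B_s\subset T_pM$ in the pulled back metric. Hence
\[
\frac{\nu_x(4r)}{\nu_x(3r)}\le\frac{\vol B_6{}_r}{\vol B_r}\le24^n.
\]

Each such $v$ extends to a local inverse of $\exp_p$ near $x$. Backward transport along the corresponding geodesics defines a local $1$-form $h_v$. The area estimate in the proof of Lemma \ref{loops} gives $\|\nabla h_v\|\le C\epsilon r$ for $|v|\le4r$, and any two of these forms differ by at most $\phi$.

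Let $\psi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,3r]$, supported in $[0,4r)$, and with $|\psi'|\le2/r$. Put $\psi_v=\psi(|v|)^n$ and $\omega=\sum\psi_vh_v/\sum\psi_v$. The first estimate holds by convexity. For the second, note that
\[
\nabla\omega=\frac{\sum\psi_v\nabla h_v+\sum d\psi_v\otimes(h_v-\omega)}{\sum\psi_v}.
\]
By H\"older's inequality,
\[
\sum|d\psi_v|\le\frac{2n}r\Big(\sum\psi_v\Big)^{1-1/n}\nu_x(4r)^{1/n}\le\frac{48n}r\sum\psi_v.\qedhere
\]
\end{proof}

\begin{Prop}\label{coframe}
There are a regular cover $\hat M\to M$ with finite deck group $P$, a homomorphism $\rho:P\to O(n)$, and a coframe $\omega$ on $\hat M$ such that $a^*\omega=\rho(a)\omega$ for all $a\in P$, and
\[
\diam(g_\omega)\sup|T|\le\delta,\qquad e^{-\delta}g\le g_\omega\le e^{\delta}g,\qquad \delta=n^{Cn}\epsilon^{1/8}.
\]
\end{Prop}

\begin{proof}
Call two loops of length at most $L/2$ equivalent if their holonomies are at distance less than $1$. By Proposition \ref{gap}, that distance is then at most $\phi$. So this is an equivalence relation, it has at most $N$ classes, and it respects concatenation whenever the lengths remain at most $L/2$.

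For $3j\le L/2$, let $P_j$ be the set of classes of products of $j$ loops of length at most $3$. These sets increase, so $P_j=P_{j+1}$ for some $j\le N$. Adding one factor at a time shows that $P_i=P_j$ for all larger $i$. Since $\diam\le1$, a loop of length at most $i$ has the same holonomy as a product of $i$ loops of length at most $3$.

Put $r=3N+1$, and note that $L\ge1000r$. It follows that the classes of loops of length at most $100r$ form a finite group $P$. Each $a\in P$ is represented by a loop $\sigma^a$ of length at most $r-1$.

For each $x$, fix a shortest path $\zeta_x$ from $p$ to $x$. For a path $\sigma$ from $x$ to $y$ of length at most $20r$, let $\chi(\sigma)\in P$ be the class of $\zeta_x\sigma\bar\zeta_y$. This assignment is multiplicative, so by subdivision it extends to all paths. It is trivial on sufficiently small loops at any point, hence invariant under homotopy. We obtain a surjective homomorphism $\chi:\pi_1(M,p)\to P$. Let $(\hat M,\hat p)$ be the cover corresponding to its kernel.

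Every point of $\hat M$ is the endpoint of the lift of some $\sigma^a\zeta_x$, so it is within distance $r$ of $\hat p$. Loops at $\hat p$ of length at most $10r$ lie in the trivial class. So Lemma \ref{average} gives a $1$-form $\omega'$ on $\hat M$. By Lemma \ref{kazhdan}, there is a homomorphism $\rho$ with $\|\rho(a)-h(\sigma^a)\|\le C\phi$.

If a path $\sigma$ of length at most $r$ lifts to a path from $\hat p$ to $\hat x$, then $\sigma^a\sigma$ lifts to a path from $\hat p$ to $a\hat x$. Therefore $\|a^*\omega'-\rho(a)\omega'\|\le C\phi$. The form
\[
\omega=\frac1{|P|}\sum_{a\in P}\rho(a)^{-1}a^*\omega'
\]
is equivariant. It is pointwise within $C\phi$ of a linear isometry, so it is a coframe. Finally,
\[
r|T|\le Cnr\sup\|\nabla\omega'\|\le Cn(\epsilon r^2+n\phi)\le n^{Cn}\epsilon^{1/8}.\qedhere
\]
\end{proof}

\section{Proofs of the Main Theorems}

The following smoothing estimate drives the iteration. Short time existence and higher derivative estimates are treated in the appendix.

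\begin{Lem}\label{smooth}
Suppose that initially $|S-S_*|\le\mu\le1/10$ for a constant array $S_*$ with $|S_*|\le1/2$. Then the solution of \eqref{flow} extends to $[0,1]$, and there
\[
|S-S_*|\le2\mu,\qquad |DS|\le4\mu/\sqrt t.
\]
Lengths of tangent vectors change by a factor between $e^{-8\mu}$ and $e^{8\mu}$.
\end{Lem}

\begin{proof}
Put $u=|S-S_*|^2$ and $w=|DS|^2$. By \eqref{evolS},
\[
(\partial_t-\Delta_\omega)u\le-w+|S|^2u,\qquad (\partial_t-\Delta_\omega)w\le\tfrac12|S|^2w+2w^{3/2}.
\]
As long as $t\le1$, $|S|\le1$ and $t\sqrt w\le1$, it follows that
\[
(\partial_t-\Delta_\omega)(tw+4u)\le4u\le tw+4u.
\]
The maximum principle gives $tw+4u\le4e\mu^2$, which implies the stated bounds. These in turn give $|S|\le0.7$ and $t\sqrt w\le0.4$. So the provisional assumptions persist by continuity, and by the appendix the solution extends to $[0,1]$. The last statement follows from $|F|\le|DS|$ and $\int_0^14\mu t^{-1/2}dt=8\mu$.
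\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By parabolic rescaling we may assume $d_0=1/10$. Then $\mu_0:=\sup|S(0)|=10C_0\delta\le1/100$ when $c$ is small. Put $\mu_j=2^{-j}\mu_0$ and $S_0=0$. We claim that the solution exists up to each integer time $j$, and that at that time
\[
|S-S_j|\le\mu_j
\]
for a constant array $S_j$ with $|S_j|\le2\sum_{i<j}\mu_i$.

Assume this up to time $j$. Lemma \ref{smooth} extends the solution to time $j+1$. The total distortion of lengths up to that time is at most $e^{16\mu_0}$, so the diameter is at most $1/8$. Also $|DS|\le4\mu_j$ at time $j+1$. Let $S_{j+1}$ be the value of $S$ at one point at that time. Then $|S_{j+1}-S_j|\le2\mu_j$, and
\[
|S-S_{j+1}|\le\diam\cdot\sup|DS|\le\mu_j/2.
\]
This proves the claim. It also gives $|S|\le4\mu_0$ and the asserted bounds for the metric.

For $t\ge1$, apply Lemma \ref{smooth} on $[t-1,t]$ to get $|DS|\le C\mu_02^{-t}$. Together with the estimate on $[0,1]$, this is the asserted bound for $DT$.

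By the appendix, $\omega(t)$ converges smoothly to a coframe $\omega_\infty$, and equivariance is preserved. The torsion of $\omega_\infty$ is constant, and its norm times the diameter is at most $5d_0T_0\le10^{-4}$. After rescaling to diameter one, Lemma \ref{nil} shows that the resulting Lie algebra is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Rescale so that $\diam=1$. If $C_*$ is large, the coframe of Proposition \ref{coframe} satisfies the hypothesis of Theorem \ref{B}. We obtain a coframe $\omega_\infty$ on $\hat M$ with $a^*\omega_\infty=\rho(a)\omega_\infty$, whose dual frame spans a nilpotent Lie algebra $\mathfrak g$.

The lift of $\omega_\infty$ identifies the universal cover of $M$ with the simply connected Lie group $G$ of $\mathfrak g$, carrying its Maurer--Cartan form. Each deck transformation multiplies this form by a constant matrix in $\rho(P)$. Such a diffeomorphism is a left translation composed with an automorphism whose differential is that matrix. Hence $\pi_1(M)$ is a discrete subgroup of $G\rtimes\rho(P)$ acting freely, and $M$ is an infranil manifold. This proves 1).

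Since $\rho$ is orthogonal, the metric of $\omega_\infty$ descends to $M$. Statement 2) follows from the metric bounds in Proposition \ref{coframe} and Theorem \ref{B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Apply Lemma \ref{average} with $r=\diam$. It gives a coframe with
\[
n\diam(g_\omega)\sup|T|\le Cn^2(cn^{-2}+cn^{-2}).
\]
For small $c$, Theorem \ref{B} applies with $P$ trivial. The argument just given then shows that $M$ is the quotient of $G$ by a discrete group of left translations.
\end{proof}

\appendix
\section{Existence and Higher Derivative Estimates}

The arguments here are qualitative, and the constants $A$ may depend on $n$, on the order of differentiation, and on the solution.

For short time existence we use DeTurck's method \cite{DeT83}. Let $\bar\nabla$ be the Levi-Civita connection of the initial metric, let $g=g_\omega$, and put $W=(g^{\lambda\mu}\bar\nabla_\lambda\omega^a_\mu)e_a$. In local coordinates, up to terms with at most one derivative of $\omega$,
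\[
F^a_j\omega^j_\nu\equiv g^{\lambda\mu}\partial_\lambda(\partial_\mu\omega^a_\nu-\partial_\nu\omega^a_\mu),\qquad (\mathcal L_W\omega^a)_\nu\equiv g^{\lambda\mu}\partial_\nu\partial_\lambda\omega^a_\mu.
\]
So the system $\partial_t\omega=F\omega+\mathcal L_W\omega$ is strictly parabolic, and it has a unique solution for a short time. Pulling back by the flow of $-W$ gives a solution of \eqref{flow}.

If the initial coframe is equivariant, the modified system is invariant under $\omega\mapsto\rho(a)^{-1}a^*\omega$. By uniqueness its solution is equivariant, and $W$ is $P$-invariant. Hence the resulting solution of \eqref{flow} is equivariant too.

Let $k\ge2$. Suppose that on a time interval $[s,s']$ of length at most one we have $|T|\le A$, and $|D^jT|\le\varepsilon\le A$ for $1\le j<k$. Then \eqref{evol} gives
\begin{align*}
(\partial_t-\Delta_\omega)|D^kT|^2&\le A|D^kT|^2+A\varepsilon^2,\\
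(\partial_t-\Delta_\omega)|D^{k-1}T|^2&\le-|D^kT|^2+A\varepsilon^2.
\end{align*}
Apply the maximum principle to $(t-s)|D^kT|^2+(A+1)|D^{k-1}T|^2$. After enlarging $A$, it yields $|D^kT|^2\le A\varepsilon^2/(t-s)$. By induction, bounds for $T$ and $DT$ give bounds for every $D^kT$ at later times. Likewise, exponential decay of $DT$ gives exponential decay of every $D^kT$ with $k\ge1$.

Finally, write $\omega(t)=Z(t)\omega(0)$, so that $\partial_tZ=FZ$. Derivatives along the initial frame are combinations, with coefficients from $Z$, of the derivatives $D_i$ at time $t$. Suppose that every $\sup|D^kF|$ is integrable in time near the end of the existence interval. Gronwall's inequality and induction on the order then show that $Z^{-1}$ is bounded and that $Z$ converges in every $C^k$ norm.

This applies at a finite time up to which $T$ and $DT$ stay bounded, where the flow can then be restarted. It also applies as $t\to\infty$ in the proof of Theorem \ref{B}.

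\end{document}
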